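\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\wE}{\widetilde E}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Broer's conjecture]
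{Broer's conjecture and\\
$F$-regular linear quotient singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A50; Secondary 13A35, 14B05, 20F55}
\keywords{modular invariant theory, Broer's conjecture, pseudoreflection,
direct summand property, Steinberg's theorem, $F$-regular singularity}

\begin{document}
\raggedbottom
\begin{abstract}
We prove Broer's conjecture: over any field, a finite linear group has polynomial invariants if and only if it is generated by pseudoreflections and its invariant ring is a direct summand of the polynomial ring. The proof also gives forms of the Chevalley--Shephard--Todd theorem and of Steinberg's fixed point theorem that hold for every pseudoreflection group in every characteristic. It follows that every strongly $F$-regular linear quotient singularity is a tame quotient singularity.
\end{abstract}
\maketitle

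\section{Introduction}
A finite linear group of order invertible in the ground field has polynomial invariants exactly when it is generated by pseudoreflections \cite{ST54,Che55,Serre68}. Serre showed that in the modular case this condition remains necessary but is no longer sufficient \cite{Serre68}. Two ways of completing it have been proposed. The first, due to Kemper and Malle, is to require polynomial invariants for the pointwise stabilizers of all nonzero subspaces. They proved this criterion for irreducible groups \cite{KM97}, Braun proved it for subgroups of $\mathrm{SL}(V)$ \cite{Braun24}, and Chen recently proved it in general \cite[Theorem~1.1]{Chen26}. The criterion is recursive, and it gives no information when the group fixes a nonzero vector, since the group is then one of the stabilizers. The second, conjectured by Broer \cite{Broer05}, is to require that the invariant ring be a direct summand of the polynomial ring. A prototype is Demazure's theorem on Weyl groups with invertible torsion index \cite{Dem73}. Broer proved his conjecture for abelian groups \cite{BroerAb10} and, using the classification, for irreducible groups \cite{Broer10}. For $p$-groups it is a form of a conjecture of Shank and Wehlau \cite{SW99}, and this case was settled by Chen \cite[Theorem~1.3]{Chen26}. We refer to \cite{Chen26} for further cases, among them groups without transvections. The general conjecture is deferred there to a separate paper, which we have not seen. We prove it here, in a local form that determines the whole singular locus.

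Throughout, $k$ is a field of characteristic exponent $p$, so that $p=1$ in characteristic zero. Let $V$ be a $k$-vector space of finite dimension $n\geq1$, let $G\leq\GL(V)$ be finite, and put
\[
S=k[V]=\Sym_k(V^*),\qquad R=S^G.
\]
An element $s$ is a pseudoreflection if $\rank(s-1)=1$. For $H\leq G$, the pseudoreflections in $H$ generate a normal subgroup $N(H)$ of $H$, and we put $N=N(G)$. The pointwise stabilizer of a subspace $U\subseteq V$ is denoted by $G_U$. A ring extension \emph{splits} if the smaller ring is a direct summand of the larger as a module over itself.

\begin{theorem}\label{thm:main}
Suppose that $G$ is generated by pseudoreflections, and let $\fp$ be a prime ideal of $R$. Then $R_\fp$ is regular if and only if $R_\fp\subseteq S_\fp$ splits.

Consequently, for an arbitrary finite linear group $G$, the ring $R$ is polynomial if and only if $G$ is generated by pseudoreflections and $R\subseteq S$ splits.
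\end{theorem}

The Kemper--Malle criterion follows, with a weaker hypothesis imposed on a single stabilizer (Corollary~\ref{cor:relative}). We deduce Theorem~\ref{thm:main} from a degree bound for the graded ring
\[
E=\End_R(S).
\]
This ring contains $S$, acting by multiplication, and $G$. We regard it as a left $S$-module, and write $E_{<0}$ for the span of its homogeneous elements of negative degree.

\begin{theorem}\label{thm:operators}
For every finite linear group $G$, the graded vector spaces $\Tor_i^S(k,E)$, $i\geq0$, vanish in positive degrees, and
\[
E=\sum_{g\in G}Sg+SE_{<0}.
\]
\end{theorem}

The theorem needs no hypothesis on $R$, and it has consequences when $R$ is not polynomial. In the nonmodular case, the next result contains the Chevalley--Shephard--Todd theorem. Its first assertion extends to all finite linear groups the familiar correspondence for nonmodular groups without pseudoreflections \cite{Aus86}.

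\begin{theorem}\label{thm:degrees}
Up to isomorphism and shift, the number of indecomposable graded summands of the $R$-module $S$ equals the number of simple $k[G/N]$-modules. In particular, there is only one if and only if $G/N$ is a $p$-group. In that case there are an indecomposable graded $R$-module $Q$ and a homogeneous regular sequence $f_1,\ldots,f_n$ in $S$, of degrees $d_1,\ldots,d_n$, such that
\[
S\cong Q\otimes_k S/(f_1,\ldots,f_n)
\]
as graded $R$-modules, with $R$ acting on the first factor. The rank $|G|/(d_1\cdots d_n)$ of $Q$ is a power of $p$, and it equals one if and only if $R$ is polynomial.
\end{theorem}

Thus every pseudoreflection group has degrees, whose product is the group order up to a power of $p$. The closest earlier result is the theorem of Kac and Peterson that the ideal of generalized invariants is a complete intersection \cite{KP85}. Their ideal is defined by Demazure operators. Ours is defined by all of $E$, which is what ties it to the $R$-module structure of $S$.

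In characteristic zero, Steinberg proved that pointwise stabilizers in a pseudoreflection group are again generated by pseudoreflections \cite{Ste64}. This holds in any characteristic when $R$ is polynomial \cite{Serre68}, but there are many modular counterexamples \cite{KM97,Broer10}. We show that the failure is always confined to the prime $p$.

\begin{theorem}\label{thm:steinberg}
If $G$ is generated by pseudoreflections, then $G_U/N(G_U)$ is a $p$-group for every subspace $U\subseteq V$.
\end{theorem}

Chen reduced isolated linear quotient singularities to tame ones \cite[Corollary~1.4]{Chen26}. Theorem~\ref{thm:main} does the same for strongly $F$-regular linear quotients, whatever the dimension of the singular locus.

\begin{corollary}\label{cor:tame}
Let $k$ be algebraically closed of positive characteristic. The following are equivalent:
\begin{enumerate}
\item $R$ is strongly $F$-regular;
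\item $R\subseteq S$ splits;
\item $S^N$ is polynomial and $p\nmid[G:N]$;
\item $V/G\simeq\mathbb A_k^n/\Gamma$ for a finite subgroup $\Gamma\leq\GL_n(k)$ of order prime to $p$ that contains no pseudoreflections.
\end{enumerate}
In \textup{(iv)} one can take $\Gamma\cong G/N$ and an isomorphism that matches the images of the origins.
\end{corollary}

Serre formulated the classical theorem for actions on regular local rings. Theorem~\ref{thm:main} does not extend to that setting: Proposition~\ref{prop:integral} gives a counterexample, which comes from a reflection group of order eight over $\mathbb Z$.

\section{The direct summand criterion}\label{sec:criterion}
We begin with Theorem~\ref{thm:operators}. The proof compares $E$ with the corresponding rings for proper subgroups. These behave like the local functors on hyperplane arrangements used by Solomon and Terao \cite{SolT87} and by Yuzvinsky \cite{Yuz91}; see also \cite{Muc20}. Invariance under translation by $V^G$ is used as well, as it is in \cite{Broer10}.

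Let $K$ be the fraction field of $S$. For $H\leq G$ put $E_H=\End_{S^H}(S)$, a graded subring of $E$ that is finitely generated as a left $S$-module. By Galois theory, the elements of $E_H$ are the operators
\[
\phi=\sum_{h\in H}c_hh,\qquad c_h\in K,
\]
that map $S$ into $S$, and the coefficients $c_h$ are unique. Let $A_H\subseteq\prod_{h\in H}S$ be the $S$-span of the tuples $(h(f))_{h\in H}$ with $f\in S$. It is an $S$-subalgebra of rank $|H|$, and the pairing $(\phi,a)\mapsto\sum c_ha_h$ identifies
\begin{equation}\label{eq:dual}
E_H=\Hom_S(A_H,S).
\end{equation}
In particular, $E_H$ is a reflexive $S$-module, and $A_H$ acts on it by multiplying coefficients. Put
\[
\wE_H=\sum_{g\in G}E_Hg=\bigoplus_{Hg\in H\backslash G}E_Hg\subseteq E.
\]
As a graded left $S$-module, $\wE_H$ is a direct sum of unshifted copies of $E_H$. These submodules increase with $H$, from $\wE_1=\bigoplus_g Sg$ to $\wE_G=E$. Localizations at primes of $S$ always refer to the left module structure. The inertia group of a prime $\fq\subseteq S$ is $\{g\in G:(g-1)V^*\subseteq\fq\}$.

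\begin{lemma}\label{lem:local}
If $I$ is the inertia group of $\fq$, then $(\wE_{H\cap I})_\fq=(\wE_H)_\fq$ for every $H\leq G$.
\end{lemma}

\begin{proof}
If $h,h'\in H$ lie in different right cosets of $H\cap I$, there is an $x\in V^*$ with $h(x)-h'(x)\notin\fq$. The tuple
\[
u_{h,h'}=\left(\frac{g(x)-h'(x)}{h(x)-h'(x)}\right)_{g\in H}\in(A_H)_\fq
\]
has entry $1$ at $h$ and entry $0$ at $h'$. Hence $(A_H)_\fq$ contains the characteristic function
\[
1-\prod_{h\in C}\Bigl(1-\prod_{h'\in H\setminus C}u_{h,h'}\Bigr)
\]
of each coset $C=(H\cap I)h_0$. Let $\phi=\sum c_hh\in E_H$. It follows that $\phi_C=\sum_{h\in C}c_hh$ satisfies $t\phi_C\in E_H$ for some $t\in S\setminus\fq$. Then $t\phi_Ch_0^{-1}$ preserves $S$ and involves only elements of $H\cap I$, so it belongs to $E_{H\cap I}$. Summing over $C$ gives $\phi\in(\wE_{H\cap I})_\fq$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:operators}]
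We prove the first assertion by induction on $|G|$. For $G=1$ we have $E=S$, so assume $G\neq1$.

\emph{Step 1: removing the fixed space.} Let $S'\subseteq S$ be the subalgebra generated by the linear forms $g(x)-x$, for $g\in G$ and $x\in V^*$. It is a polynomial ring in $r\geq1$ variables, and $S$ is a polynomial ring over it. For $H\leq G$, the $S$-algebra $A_H$ is generated by the tuples $(h(x)-x)_{h\in H}$. They generate an $S'$-subalgebra $A'_H\subseteq\prod_HS'$, and $A_H=S\otimes_{S'}A'_H$ by flatness. By \eqref{eq:dual},
\[
E_H=S\otimes_{S'}\Hom_{S'}(A'_H,S'),
\]
and the second factor consists of the elements of $E_H$ with coefficients in the fraction field of $S'$. Let $\wE'_H$ be the set of elements of $\wE_H$ with coefficients in that field. These are finitely generated graded torsion-free $S'$-modules, increasing with $H$, and
\[
\wE_H=S\otimes_{S'}\wE'_H,\qquad \Tor_i^S(k,\wE_H)=\Tor_i^{S'}(k,\wE'_H).
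\]

\emph{Step 2: a complex with homology of finite length.} List the proper subgroups of $G$ as $H_1,\ldots,H_l$. For $\sigma\subseteq\{1,\ldots,l\}$ put $H_\sigma=\bigcap_{i\in\sigma}H_i$, with $H_\varnothing=G$. Alternating sums of inclusions define a complex of graded $S'$-modules
\[
C:\quad0\to C_l\to\cdots\to C_1\to C_0\to0,\qquad C_j=\bigoplus_{|\sigma|=j}\wE'_{H_\sigma}.
\]
Let $\fq'\neq S'_+$ be a prime of $S'$, and let $\fq=\fq'S$. Some $g(x)-x$ lies outside $\fq$, so the inertia group of $\fq$ is one of the $H_i$. By Lemma~\ref{lem:local}, the inclusion $\wE_{H_{\sigma\cup\{i\}}}\subseteq\wE_{H_\sigma}$ is an equality at $\fq$ for every $\sigma\not\ni i$. Thus $S_\fq\otimes_{S'}C$ is the mapping cone of an isomorphism and is exact. Since $S_\fq$ is faithfully flat over $S'_{\fq'}$, the complex $C_{\fq'}$ is exact. Hence the homology of $C$ has finite length.

\emph{Step 3: comparing degrees.} Let $\Lambda$ be the Koszul resolution of $k$ over $S'$, so that $\Lambda_i$ is a sum of copies of $S'(-i)$ for $0\leq i\leq r$. By induction, $\Lambda\otimes C_j$ is exact in positive internal degrees for every $j\geq1$. Therefore
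\begin{equation}\label{eq:compare}
H_i(\Lambda\otimes C)_d\cong\Tor_i^{S'}(k,C_0)_d\qquad(d>0).
\end{equation}
The right side vanishes for $i\geq r$, because $C_0$ is torsion-free and $r\geq1$.

We claim that the left side vanishes for every $i$. This is clear if $C$ is exact. Otherwise, let $e$ be the largest internal degree in which $C$ has homology, say $H_j(C)_e\neq0$. The complex $\Lambda_i\otimes C$ is exact in internal degrees greater than $e+i$. Hence $\Lambda\otimes C$ is exact in internal degrees greater than $e+r$, and
\[
H_{r+j}(\Lambda\otimes C)_{e+r}\cong H_j(C)_e\neq0.
\]
Since $r+j\geq r$, equation \eqref{eq:compare} forces $e+r\leq0$. This proves the claim, and with it the first assertion.

For the second, put $M=E/\wE_1$. As $\wE_1$ is free on generators of degree zero, $\Tor_0^S(k,M)$ and $\Tor_1^S(k,M)$ vanish in positive degrees. Thus the generators and relations in a minimal presentation of $M$ all have degree at most zero. By minimality, no relation can involve a generator of degree zero, so these generators span a free summand of $M$. But $M$ is a torsion module, since $E$ and $\wE_1$ both have rank $|G|$. Therefore $M$ is generated in negative degrees.
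\end{proof}

Call an element $m$ of a left $E$-module \emph{invariant} if $\phi m=\phi(1)m$ for all $\phi\in E$. Then $\phi(fm)=\phi(f)m$ for all $f\in S$, so $f\mapsto fm$ is a homomorphism of $E$-modules. The next lemma takes the place of averaging in Serre's proof of the classical theorem \cite{Serre68} and in its relative version \cite[Theorem~1.2]{Chen26}.

\begin{lemma}\label{lem:lowest}
If $G$ is generated by pseudoreflections, then $E=S\oplus SE_{<0}$. In a graded $E$-module that is bounded below, every element of least degree is invariant.
\end{lemma}

\begin{proof}
Let $s$ be a pseudoreflection and let $\alpha$ span $(s-1)V^*$. The Demazure operator $\alpha^{-1}(s-1)$ lies in $E_{-1}$, so $s-1\in SE_{<0}$. The space $SE_{<0}$ is stable under right multiplication by $G$. The identity $gh-1=(g-1)h+(h-1)$ therefore gives $g-1\in SE_{<0}$ for all $g\in G$. By Theorem~\ref{thm:operators}, $E=S+SE_{<0}$. Since $SE_{<0}$ kills $1\in S$, the sum is direct, and $\phi-\phi(1)\in SE_{<0}$ for every $\phi\in E$. Finally, $SE_{<0}$ kills every element of least degree in a graded module.
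\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The module $S_\fp$ is maximal Cohen--Macaulay over $R_\fp$. If $R_\fp$ is regular, then $S_\fp$ is free and $1$ belongs to a basis, so the inclusion splits.

For the converse, put
\[
\mathfrak a=\{\psi(1):\psi\in\Hom_R(S,R)\}.
\]
The inclusion $R_\fp\subseteq S_\fp$ splits if and only if $\mathfrak a\not\subseteq\fp$. Let $\mathfrak t\subseteq E$ be the span of the operators $f\psi$ with $f\in S$ and $\psi\in\Hom_R(S,R)$. It is a graded two-sided ideal. The left $E$-module $E/\mathfrak t$ is Noetherian, so repeated use of Lemma~\ref{lem:lowest} gives a finite filtration of it whose factors are generated by invariant elements $m_1,\ldots,m_l$. Each factor is killed by $\mathfrak t$. For $\psi\in\Hom_R(S,R)\subseteq\mathfrak t$ we get
\[
\psi(1)m_i=\psi m_i=0.
\]
As $R$ is central in $E$, the ideal $\mathfrak a$ kills every factor, and so $\mathfrak a^l\subseteq\mathfrak t$. If $\mathfrak a\not\subseteq\fp$, it follows that $\id\in\mathfrak t_\fp$. By the dual basis lemma, $S_\fp$ is free over $R_\fp$. Regularity descends along this faithfully flat extension, so $R_\fp$ is regular.

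The graded algebra $R$ is polynomial if and only if it is regular at $R_+$, and the graded ideal $\mathfrak a$ equals $R$ if and only if $\mathfrak a\not\subseteq R_+$. The second assertion now follows from Serre's theorem that $G=N$ whenever $R$ is polynomial \cite{Serre68}.
\end{proof}

The ideal $\mathfrak a$ is explicit. Let $\theta$ be a homogeneous generator of the Dedekind different of $S$ over $R$, and let $\Tr=\sum_{g\in G}g$. Then $\mathfrak a=\Tr(\theta^{-1}S)$; see \cite{Broer05}. For a pseudoreflection group, this ideal therefore cuts out the nonregular locus of $V/G$. In particular, $R$ is polynomial if and only if the linear functional $f\mapsto\Tr(f/\theta)$ on forms of degree $\deg\theta$ is nonzero.

\begin{corollary}\label{cor:relative}
Suppose that $G$ is generated by pseudoreflections. If $S^H\subseteq S$ splits for some subgroup $H$ of index prime to $p$, then $R$ is polynomial.
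\end{corollary}

\begin{proof}
Follow a retraction $S\to S^H$ by the map $[G:H]^{-1}\sum_{gH\in G/H}g$ from $S^H$ to $R$, and apply Theorem~\ref{thm:main}.
\end{proof}

When $S^H$ is polynomial, this is \cite[Theorem~1.2]{Chen26}. As in that paper, one obtains the Kemper--Malle criterion by taking for $H$ the stabilizer of a nonzero vector fixed by a Sylow $p$-subgroup.

\section{Degrees and pointwise stabilizers}\label{sec:degrees}
We first extend Lemma~\ref{lem:lowest} to arbitrary groups. Put $\mathfrak n=SE_{<0}$.

\begin{lemma}\label{lem:general}
We have $E=\wE_N$ and $E=\mathfrak n\oplus\bigoplus_{Ng\in N\backslash G}Sg$. Moreover, $\mathfrak n$ is the left ideal of operators that vanish on $S^N$, and $E_0/\mathfrak n_0\cong k[G/N]$.
\end{lemma}

\begin{proof}
A nonidentity element of the inertia group of a height one prime is a pseudoreflection. By Lemma~\ref{lem:local}, the reflexive modules $\wE_N\subseteq E$ agree in codimension one, so they are equal. Lemma~\ref{lem:lowest} for $N$ now gives the decomposition of $E$, with $\mathfrak n=\bigoplus_{Ng}S(E_N)_{<0}\,g$. The operators in $(E_N)_{<0}$ are $S^N$-linear and kill $1$, so $\mathfrak n$ vanishes on $S^N$. On the other hand, the cosets of $N$ induce distinct automorphisms of $S^N$, and these are linearly independent over $K$. This identifies $\mathfrak n$. Restriction to $S^N$ gives the ring isomorphism.
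\end{proof}

Let $M\neq0$ be a graded $E$-module that is bounded below. Its component of least degree is killed by $\mathfrak n$ and is a $k[G/N]$-module. By Lemma~\ref{lem:general}, a vector in this component that is fixed by $G/N$ is invariant. Hence
\begin{equation}\label{eq:invariant}
\text{$M$ has a nonzero invariant of least degree if $G/N$ is a $p$-group.}
\end{equation}

The $E$-submodules of $S$ are ideals, which we call \emph{stable}. Every proper graded stable ideal lies in $S_+$, so there is a largest one, $J$. The quotient $L=S/J$ is a graded simple $E$-module, and it is finite-dimensional because $R_+S\subseteq J$.

The proof that $J$ is a complete intersection uses the following theorem of Gulliksen \cite[Proposition~1.4.9]{GL69}; for this formulation see \cite[Section~3.2]{Briggs22}. Let $I$ be a proper ideal of finite projective dimension in a Noetherian local ring $A$. Then the first Koszul homology of a minimal generating set of $I$ has no nonzero free $A/I$-summand.

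\begin{proposition}\label{prop:ci}
If $G/N$ is a $p$-group, then $J$ is generated by a homogeneous regular sequence of length $n$.
\end{proposition}

\begin{proof}
Put $J_0=0$. As long as $J_{i-1}\neq J$, use \eqref{eq:invariant} to choose a homogeneous $f_i\in J$ whose class is a nonzero invariant of least degree in $J/J_{i-1}$, and put $J_i=J_{i-1}+Sf_i$. Each $J_i$ is stable, and
\begin{equation}\label{eq:triangular}
\phi(hf_i)\equiv\phi(h)f_i\pmod{J_{i-1}}\qquad(\phi\in E,\ h\in S).
\end{equation}
The process stops at some $J_m=J$. The degrees $d_i=\deg f_i$ are nondecreasing and $f_i\notin J_{i-1}$, so $f_1,\ldots,f_m$ generate $J$ minimally.

Order $\mathbb N^m$ lexicographically, with the first coordinate most significant. For $a\in\mathbb N^m$ write $f^a=f_1^{a_1}\cdots f_m^{a_m}$ and put
\[
F_a=\sum_{b\geq a}Sf^b,\qquad F_a^+=\sum_{b>a}Sf^b.
\]
This filtration is multiplicative and is finite in each degree. Use \eqref{eq:triangular} to move the factors of $f^a$ past $\phi$, starting with $f_1$. The errors made in moving $f_i$ lie in $f_1^{a_1}\cdots f_{i-1}^{a_{i-1}}J_{i-1}\subseteq F_a^+$. Hence
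\[
\phi(hf^a)\equiv\phi(h)f^a\pmod{F_a^+}.
\]
Thus $F_a$ and $F_a^+$ are stable, and $F_a/F_a^+$ is a quotient of the $E$-module $S$, up to shift. It is killed by $J$, so it is either zero or a shift of $L$. The associated graded ring is therefore
\[
\gr S\cong L\otimes_kB,\qquad B=k[X_1,\ldots,X_m]/\mathfrak b,
\]
where $\mathfrak b$ is the proper ideal spanned by the monomials $X^a$ with $F_a=F_a^+$.

Suppose that $\mathfrak b\neq0$, and let $X^\mu$ be its least monomial. Let $\Omega$ be the Koszul complex of $f_1,\ldots,f_m$ over $S$. Filter it by giving the $i$th exterior generator the same weight as $f_i$. Then $\gr\Omega$ is the Koszul complex of $X_1,\ldots,X_m$ over $\gr S$, so
\[
H_j(\gr_a\Omega)\cong L\otimes_k\Tor_j^{k[X]}(k,B)_a.
\]
Here $\Tor_0$ occurs only in multidegree $0$, and $\Tor_1$ occurs in the multidegrees of the minimal generators of $\mathfrak b$, the least of which is $\mu$. The multidegrees in $\Tor_2$ are those of proper multiples of these generators, so they exceed $\mu$. Since the filtration is finite in each internal degree, we obtain
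\[
H_1(\Omega/F_\mu\Omega)=H_2(\Omega/F_\mu\Omega)=0,\qquad H_0(F_\mu^+\Omega)=0.
\]
The long exact sequences now give an $S$-linear surjection
\[
H_1(\Omega)\longrightarrow H_1(\Omega/F_\mu^+\Omega)\cong H_1(\gr_\mu\Omega)\cong L,
\]
up to shift. So $H_1(\Omega)$ has a nonzero free $S/J$-summand. After localization at $S_+$, this contradicts Gulliksen's theorem.

Hence $\mathfrak b=0$, and the Hilbert series of $L$ is $\prod_{i=1}^m(1-t^{d_i})/(1-t)^n$. Since $L$ is nonzero and finite-dimensional, $m=n$. The $f_i$ are then a system of parameters of $S$, and so a regular sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degrees}]
By the graded Krull--Schmidt theorem, we may write
\[
S\cong\bigoplus_{i=1}^tQ_i\otimes_kB_i,
\]
where the $Q_i$ are indecomposable graded $R$-modules, no two isomorphic up to shift, and the $B_i$ are nonzero finite-dimensional graded vector spaces. Let $D_i$ be the residue division algebra of the local ring $\End_R(Q_i)_0$. A homogeneous endomorphism of $Q_i$ of nonzero degree is not invertible, so the quotient of $E$ by its graded radical is $\prod_i\End_k(B_i)\otimes_kD_i$. Up to shift, the graded simple $E$-modules are therefore the $t$ modules $B_i\otimes_kD_i$.

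We count these modules in a second way. If $M$ is graded simple with least degree zero, then $M_0$ is a simple module over $E_0/\mathfrak n_0=k[G/N]$. Conversely, let $W$ be a simple $k[G/N]$-module. By Lemma~\ref{lem:general}, the graded $E$-module
\[
\Delta(W)=(E/\mathfrak n)\otimes_{k[G/N]}W
\]
is zero in negative degrees and is generated by $\Delta(W)_0=W$. Its proper graded submodules lie in positive degrees, so it has a unique graded simple quotient. This quotient has degree zero part $W$, and every $M$ as above with $M_0\cong W$ is a quotient of $\Delta(W)$. Hence $t$ is the number of simple $k[G/N]$-modules. It equals one exactly when $G/N$ is a $p$-group.

Assume now that $t=1$. Then $L$ is a shift of $B_1\otimes_kD_1$, and $L_0=k$ gives $D_1=k$. Thus $S\cong Q\otimes_kL$ for a shift $Q$ of $Q_1$. By Proposition~\ref{prop:ci}, $L=S/(f_1,\ldots,f_n)$ has dimension $d_1\cdots d_n$, which gives the rank of $Q$.

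Let $P$ be a Sylow $\ell$-subgroup of $G$ for a prime $\ell\neq p$. Averaging makes $S^P$ a graded $R$-summand of $S$, hence a sum of shifts of $Q$. So $\rank Q$ divides $[G:P]$ and is prime to $\ell$. It is therefore a power of $p$.

If $R$ is polynomial, then $S$ is free and $Q\cong R$. Conversely, suppose that $Q$ has rank one. The summand $Q\otimes_k L_0$ of $S$ contains $S_0$, and hence $R$. Having rank one, it lies in $S\cap K^G=R$. So $Q\cong R$, the module $S$ is free, and $R$ is polynomial.
\end{proof}

To study stabilizers, we apply Lemma~\ref{lem:lowest} to a coinduced module.

\begin{proof}[Proof of Theorem~\ref{thm:steinberg}]
Put $H=G_U$, and let $\fq$ be the ideal generated by the linear forms that vanish on $U$. Its inertia group is $H$. Let $c\in H$ have order $l$ prime to $p$. We must show that $c\in N(H)$.

The space $M=\Hom_S(E,S/\fq)$ is a left $E$-module under $(\phi\lambda)(\psi)=\lambda(\psi\phi)$. It is graded and bounded below. Put $e=l^{-1}\sum_{i=0}^{l-1}c^i$ and consider the graded submodule
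\[
M'=\{\lambda\in M:\lambda(eE)=0\}.
\]
An invariant $\lambda\in M'$ satisfies
\[
\lambda(\phi)=(\phi\lambda)(\id)=(\phi(1)\lambda)(\id)=\phi(1)\lambda(\id)\qquad(\phi\in E).
\]
Taking $\phi=e$ gives $\lambda(\id)=0$, and hence $\lambda=0$. By Lemma~\ref{lem:lowest}, $M'=0$.

For $\lambda\in M$, the map $\psi\mapsto\lambda((1-c)\psi)$ is $S$-linear, because $c$ acts trivially on $S/\fq$. It belongs to $M'$, because $(1-c)e=0$. Therefore
\begin{equation}\label{eq:lambda}
\lambda(c)=\lambda(\id)\qquad(\lambda\in M).
\end{equation}

Lemma~\ref{lem:local}, together with Lemma~\ref{lem:general} for $H$, gives
\[
E_\fq=\bigoplus_{N(H)g\in N(H)\backslash G}(E_{N(H)})_\fq\,g.
\]
Project to the summand of the trivial coset and evaluate at $1\in S$. This defines an $S_\fq$-linear map $E_\fq\to S_\fq$ that sends $\id$ to $1$ and each $g\in G\setminus N(H)$ to $0$. Clearing denominators and reducing modulo $\fq$, we obtain $\lambda\in M$ with $\lambda(\id)\neq0$ and $\lambda(g)=0$ for $g\in G\setminus N(H)$. By \eqref{eq:lambda}, $c\in N(H)$.
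\end{proof}

\section{\texorpdfstring{$F$}{F}-regular linear quotient singularities}\label{sec:singularities}
In this section $k$ is algebraically closed of positive characteristic. We use two standard facts from tight closure theory \cite{HH89,HH94b}. A direct summand of a polynomial ring over $k$ is strongly $F$-regular, and a weakly $F$-regular ring, in particular a strongly $F$-regular one, splits from every module-finite extension. The reduction to $N$ in the next proof goes back to Broer \cite{Broer05}, and the linearization is the one used in \cite[Section~3]{Chen26}.

\begin{proof}[Proof of Corollary~\ref{cor:tame}]
The facts just recalled give (iv)$\Rightarrow$(i)$\Rightarrow$(ii).

Assume (ii), and choose a retraction $e=\sum c_gg\in E$ onto $R$ of degree zero. Since $he=e$ for all $h\in G$, we have $c_g=g(c_1)$. By Lemma~\ref{lem:general}, the operator
\[
e_N:f\longmapsto\sum_{g\in N}g(c_1f)
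\]
belongs to $E_N$. It has degree zero and takes values in $S^N$. Put $\gamma=e_N(1)\in k$. Then $1=e(1)=[G:N]\gamma$. Hence $p\nmid[G:N]$, and $\gamma^{-1}e_N$ splits $S^N\subseteq S$. By Theorem~\ref{thm:main}, $S^N$ is polynomial. This proves (iii).

Assume (iii). By Maschke's theorem, $(S^N_+)^2$ has a graded $G/N$-stable complement $W$ in $S^N_+$. Then $S^N=\Sym_k(W)$, and $G/N$ acts faithfully on $W^*\cong k^n$. Its image $\Gamma$ satisfies $V/G\simeq W^*/\Gamma$, with the images of the origins corresponding. Suppose that $gN$ acts trivially modulo a height one prime of $S^N$, and let $\fq\subseteq S$ lie over that prime. The homomorphisms $S\to S/\fq$ given by $f\mapsto f$ and $f\mapsto g(f)$ agree on $S^N$, so they differ by an element of $N$. Thus $gN$ meets the inertia group of $\fq$, which is contained in $N$. Hence $g\in N$, and $\Gamma$ contains no pseudoreflections.
\end{proof}

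The implication (ii)$\Rightarrow$(iii) holds over every field, with the same proof. For a $p$-group it recovers \cite[Theorem~1.3]{Chen26}. For pseudoreflection groups, $F$-regularity can be weakened to $F$-rationality, and the conclusion holds at each point.

\begin{corollary}\label{cor:rational}
If $G$ is generated by pseudoreflections, then the $F$-rational locus of $V/G$ equals its smooth locus.
\end{corollary}

\begin{proof}
Regular rings are $F$-rational. Conversely, let $R_\fp$ be $F$-rational. It is then Cohen--Macaulay \cite{HH94a}. Since $G$ is generated by pseudoreflections, $R$ is factorial \cite[Section~3.9]{Benson93}. The canonical module of $R_\fp$ is reflexive of rank one, hence free, so $R_\fp$ is Gorenstein. A Gorenstein $F$-rational ring is weakly $F$-regular \cite{HH94a}. Thus $R_\fp\subseteq S_\fp$ splits, and Theorem~\ref{thm:main} applies.
\end{proof}

We conclude by showing that the ground field in Theorem~\ref{thm:main} cannot be replaced by $\mathbb Z$.

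\begin{proposition}\label{prop:integral}
Let $A=\mathbb Z[x_1,x_2,y]$ and $x_3=2y-x_1-x_2$. Let $s_i$ be the reflection that negates $x_i$ and fixes the other two $x_j$. The group $G=\langle s_1,s_2,s_3\rangle$ preserves $A$, and $A^G\subseteq A$ splits, but
\[
A^G\cong\mathbb Z[u_1,u_2,w,v]/(w^2-u_1u_2-4v)
\]
is not regular.
\end{proposition}

\begin{proof}
We have $s_i(y)=y-x_i$, so $s_i$ preserves $A$ and acts trivially modulo $x_i$. The element $s_1s_2s_3$ negates all linear forms and acts trivially modulo $2$. Since
\[
\sum_{g\in G}\det(g)g=(1-s_1)(1-s_2)(1-s_3)=(1-s_1s_2s_3)(1-s_1)(1-s_2),
\]
the values of this operator on $A$ are divisible by each of the pairwise nonassociate primes $2,x_1,x_2,x_3$. Hence
\[
T(f)=\frac1{2x_1x_2x_3}\sum_{g\in G}\det(g)g(f)
\]
defines an $A^G$-linear map $A\to A^G$. We have $T(x_1x_2x_3)=4$, and expanding $y^3=(x_1+x_2+x_3)^3/8$ gives $T(y^3)=3$. So $f\mapsto T((x_1x_2x_3-y^3)f)$ is a retraction.

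Put $u_1=x_1^2$, $u_2=x_2^2$ and
\[
\begin{aligned}
w&=\tfrac12(x_3^2-x_1^2-x_2^2)=2y(y-x_1-x_2)+x_1x_2,\\
v&=y(y-x_1)(y-x_2)(y-x_1-x_2).
\end{aligned}
\]
Then $w^2-u_1u_2=4v$, and all four elements lie in $A^G$. We obtain a map to $A^G$ from the hypersurface ring $B$ in the statement. It becomes an isomorphism onto $\mathbb Z[\frac12][x_1^2,x_2^2,x_3^2]$ after inverting $2$. The map $B/2B\to A/2A$ is injective, since its source is a three-dimensional domain and its image $\mathbb F_2[x_1^2,x_2^2,x_1x_2,v]$ has dimension three. As $B$ has no $2$-torsion, these two facts give $B=A^G$. The defining equation lies in the square of the maximal ideal $(2,u_1,u_2,w,v)$, so $B$ is not regular there.
\end{proof}

Localizing $A$ at $(2,x_1,x_2,y)$ gives a regular local ring with an action generated by pseudoreflections in Serre's sense, whose invariant ring is a nonregular direct summand. This example has mixed characteristic. We do not know whether there is one for a nonlinear action in equal characteristic.

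\end{document}
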